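\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\title{Construction of all instantons on domains of the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\pfend}{\hfill $\Box$ \medskip}
\newcommand{\real}{\mathbb{R}} \newcommand{\cpx}{\mathbb{C}}
\newcommand{\zed}{\mathbb{Z}} \newcommand{\quat}{\mathbb{H}}
\newcommand{\hh}{{\cal H}} \newcommand{\kk}{{\cal K}}
\newcommand{\tr}{\operatorname{tr}} \newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\s}{\sigma} \newcommand{\la}{\langle} \newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We show that every anti-self-dual unitary connection on a domain of $S^4$,
with no assumption on energy, decay or symmetry, is obtained by the ADHM
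construction from canonical operators on Hilbert space, and we characterise
the operators which occur. This gives an invertible Nahm transform for every
group of symmetries. We also prove an index theorem which needs no boundary
conditions.
\end{abstract}

\section{Introduction} \label{intro}

The construction of Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM} reduces
anti-self-dual (ASD) connections of finite energy on $\real^4$ to matrices
satisfying a quadratic equation. Nahm \cite{N} found that monopoles can be
described in the same way, with differential operators in place of matrices.
The resulting principle, the {\em Nahm transform}, says that an instanton
invariant under a group of translations $\Lambda$ should be equivalent to a
possibly singular instanton on the dual space. It has been turned into a
theorem one symmetry group at a time:

\begin{itemize}
\item The cases $\Lambda=\{0\}$ and $\Lambda=\zed^4$ are treated by Donaldson
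\& Kronheimer \cite{DK} and Braam \& van Baal \cite{BVB}.

\item For monopoles, $\Lambda=\real$, see Hitchin \cite{H} and Hurtubise \&
Murray \cite{HM}. For $\Lambda=\zed$ see \cite{NS,CH1}, for
$\Lambda=\real\times\zed$ see \cite{CK}, and for $\Lambda=\zed^3$ see
\cite{CH2}.

\item For $\Lambda=\zed^2$, Jardim \cite{J} constructed instantons from
singular Higgs pairs on a torus, and raised the question of whether this
produces all doubly-periodic instantons. The transform was inverted under
quadratic curvature decay in \cite{J2,BJ}, and for finite energy by Mochizuki
\cite{M}.

\item Less is known when the group contains rotations. A circle of rotations
gives hyperbolic monopoles \cite{A2}, which Braam \& Austin \cite{BA}
described by discrete Nahm equations when the mass is integral; see also
\cite{MS}. A screw motion gives rotating calorons, for which Cork \& Harland
\cite{CoH} have a transform that is complete when the angle is rational.
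\end{itemize}

On a non-compact quotient, each of these results assumes finite energy or
some decay, and rests on an analysis at infinity which is special to the case
at hand. The purpose of this paper is to show that completeness of the ADHM
construction does not depend on any such analysis.

Let $\Omega$ be a domain in $S^4$. Our main result, Theorem \ref{main}, is a
one-to-one correspondence between {\em all} instantons on $\Omega$ and a class
of solutions of the ADHM equation on Hilbert spaces. If the complement of
$\Omega$ is a point or a closed surface, the class is defined by the two
conditions familiar from matrices: non-degeneracy, and the absence of
summands of rank zero. For a general domain there is one further condition,
which says that the fibres move off to infinity in the Hilbert space at the
boundary.

The correspondence is natural under conformal maps, so it gives a Nahm
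transform, together with its inverse, for every symmetry group at once
(Theorem \ref{nahm}). This includes periodic instantons of infinite energy,
hyperbolic monopoles of any mass, rotating calorons of any angle, and
instantons on quotients of $\Omega$ by Kleinian groups.

Our second result computes the size of the transformed object. Let $p$ be the
density of $L^2$ harmonic spinors of an instanton of rank $n$, and let
$q=|F|^2/8\pi^2$. We find a function $m\geq0$ with
$$ \Delta m=8\pi^2(p-q), \qquad |F|^2\leq 24m^2\leq 24\pi^2np . $$
It follows that $p$ and $q$ have the same integral, finite or infinite, over
every quotient of $\real^4$ by a discrete group of symmetries (Theorem
\ref{index}).

Several ingredients are classical. The formulae of Proposition \ref{algebra},
including the one for the Green's function, were found for matrices in
\cite{CFGT,CWS}; see also \cite{O}. Recovering the data from harmonic spinors
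is the method of Corrigan \& Goddard \cite{CG} and of \cite{BVB,DK}. The idea
that an infinite-dimensional form of this algebra should describe local
solutions goes back at least to Witten \cite{W} and Nahm \cite{N}, and
Donaldson \cite{D} proved that local $SU(2)$ instantons are limits of global
ones. The new points here are these. On a bounded domain, the Dirichlet
problem makes the reciprocity argument exact, with no boundary terms. The
function $m$ then gives estimates which are independent of the domain, and
these allow us to pass to the limit for an arbitrary instanton.

The paper is arranged as follows. Section \ref{data} introduces the data and
proves the estimates. The correspondence is established in Section \ref{inv}.
Section \ref{transform} contains the index theorem and the application to the
Nahm transform. We end with the limitations of the results and some questions.


\section{ADHM data on Hilbert spaces} \label{data}

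A {\em domain} is a connected open set
$\Omega\subsetneq S^4=\real^4\cup\{\infty\}$. An {\em instanton} on $\Omega$ is
a hermitian bundle $E$ of finite rank $n$ with a smooth unitary connection
$\nabla$ whose curvature $F$ is ASD. We put $L=\nabla^*\nabla$,
$\Delta=\sum\partial_\mu^2$ and $|F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2$. Pointwise
norms of linear maps are Hilbert--Schmidt norms.

Let $\s_1,\dots,\s_4:S^+\to S^-$ be the unit quaternions, acting between two
copies of $\cpx^2$, and write $\hat x=\sum x_\mu\s_\mu$. We choose the
orientation so that the skew part of $\s_\mu^*\s_\nu$ is self-dual in
$\mu,\nu$ and that of $\s_\mu\s_\nu^*$ is ASD. For a $2\times2$ matrix $N$:
\begin{equation} \label{quat}
\sum_\mu\s_\mu N\s_\mu^*=2\tr N,\qquad
\sum_\mu\s_\mu^*N\s_\mu=2\tr N,\qquad
\sum_\mu\s_\mu\s_\nu^*\s_\mu=-2\s_\nu .
\end{equation}
Spinors are sections of $\Hom(S^\pm,E)$, and the Dirac operators are
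$$ Du=\sum\nabla_\mu u\,\s_\mu^*,\qquad D^*\chi=-\sum\nabla_\mu\chi\,\s_\mu . $$
The ASD equation says that $D^*D=L$. For $\Omega\subset\real^4$, let
$\hh(\Omega)$ be the space of $L^2$ solutions of $D^*\chi=0$.

We need a little potential theory \cite{AG}. Boundary points of $\Omega$ are
regular or irregular for the Dirichlet problem; at $\infty$ this is defined by
an inversion. The irregular points form a polar set. If the complement of
$\Omega$ is polar, for instance if it has finite 2-dimensional Hausdorff
measure, there are no regular points. If $G^0$ is the scalar Green's function
of $\Omega$, then $|x-y|^2G^0(x,y)$ is conformally invariant, and tends to zero
as $x$ tends to a regular boundary point. Finally, $|u|$ is subharmonic when
$Lu=0$, so the extended maximum principle gives:

\begin{quote}
(MP) A bounded solution of $Lu=0$ on $\Omega\cap\real^4$ vanishes if it tends
to zero at the regular boundary points in $\real^4$ and, when $\Omega$ is
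unbounded, at $\infty$.
\end{quote}

\paragraph{The data.}
An {\em ADHM datum} consists of Hilbert spaces $V,\kk$ and bounded operators
$a:V\otimes S^+\to\kk$ and $b:V\otimes S^-\to\kk$ such that $M_x=a-b\hat x$
satisfies
\begin{equation} \label{adhm}
M_x^*M_x=f_x\otimes1 \qquad (x\in\real^4)
\end{equation}
for some operators $f_x$ on $V$. An isomorphism of data is a bounded invertible
map on $V$ and a unitary map on $\kk$ which intertwine $a$ and $b$. Expanding
(\ref{adhm}) in $x$, we find self-adjoint operators $g,t_\mu$ on $V$ with
$$ b^*b=g\otimes1,\qquad b^*a=\sum t_\mu\otimes\s_\mu,\qquad
   f_x=f_0-2\sum x_\mu t_\mu+|x|^2g . $$
Put $\tau_\mu=t_\mu-x_\mu g$, so that $b^*M_x=\sum\tau_\mu\s_\mu$ and
$\partial_\mu f=-2\tau_\mu$.

Set $M_\infty=b$. The datum is {\em non-degenerate} at $x\in S^4$ if $M_x$ is
bounded below. We then let $P_x$ be the orthogonal projection onto
$E_x=\ker M_x^*$. For finite $x$ it equals $1-M_xf_x^{-1}M_x^*$. A {\em datum
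on $\Omega$} is one which is non-degenerate at every point of $\Omega$, with
$E_x$ of finite dimension. That dimension is its {\em rank}. It induces the
bundle $E\subset\Omega\times\kk$, with connection $\nabla=P\,d$.

These notions are conformally invariant. Indeed, $(a,b)$ is a map
$V\otimes\cpx^4\to\kk$, and $M_x$ is its restriction to the quaternionic line
$x\in\quat\mathbb{P}^1$. The action of $SL(2,\quat)$ only multiplies the
restriction to a given line on the right by a non-zero quaternion. So we may
place $\infty$ wherever we wish.

A datum on $\Omega$ is called
\begin{itemize}
\item {\em reduced} if it has no non-zero direct summand of rank zero;
\item {\em Dirichlet} if $P_x\xi\to0$, for every $\xi\in\kk$, as $x\in\Omega$
tends to a regular boundary point.
\end{itemize}
The second condition is empty when the complement of $\Omega$ is polar.

For $x,y\in\Omega\cap\real^4$ define
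$$ \phi=Pb,\qquad \psi=Pbf^{-1},\qquad K(x,y)=P_xP_y:E_y\to E_x . $$
Here $\phi$ and $\psi$ map $V\otimes S^-$ to $E$. For $v\in V$ we write
$\phi_v,\psi_v$ for the spinors $\phi(v\otimes\cdot),\psi(v\otimes\cdot)$.

\begin{prop} \label{algebra}
A datum on $\Omega$ induces an instanton. For $\xi\in\kk$ and $\mu\neq\nu$:
\begin{equation} \label{sections}
\nabla_\mu(P\xi)=\psi\s_\mu M^*\xi,\qquad L(P\xi)=4\psi b^*\xi,\qquad
F_{\mu\nu}=2\psi\s_\mu\s_\nu^*\phi^* .
\end{equation}
For $v\in V$:
\begin{equation} \label{spinors}
D^*\psi_v=0,\qquad L\phi_v=4\psi_{gv},\qquad D(\phi_v\s_\nu)=4\psi_{\tau_\nu v}.
\end{equation}
Finally, for $e\in E_y$ and $r=x-y$, differentiating in $x$:
\begin{equation} \label{green}
\nabla_\mu K(x,y)=-\psi(x)\s_\mu\hat r^*\phi(y)^*,\qquad
L\big(|r|^{-2}K(x,y)e\big)=4\pi^2\delta_y\,e .
\end{equation}
\end{prop}

\pf
Since $PM=0$, we have $P\partial_\mu P=\psi\s_\mu M^*$. This gives the first
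formula. It also gives the formula for
$F_{\mu\nu}=P[\partial_\mu P,\partial_\nu P]P$, which is therefore ASD. Using
$\partial_\mu f^{-1}=2f^{-1}\tau_\mu f^{-1}$, we get
\begin{equation} \label{derivs}
\nabla_\mu\phi=\sum_\nu\psi\tau_\nu\,\s_\mu\s_\nu^*,\qquad
\nabla_\mu\psi=\sum_\nu\psi\tau_\nu f^{-1}(\s_\mu\s_\nu^*+2\delta_{\mu\nu}).
\end{equation}
By (\ref{quat}), these imply the first and third formulae of (\ref{spinors}).
Differentiating $\psi\s_\mu M^*\xi$ and using $\sum\nabla_\mu\psi\,\s_\mu=0$
gives $L(P\xi)=4\psi b^*\xi$, of which $L\phi=4\psi g$ is a special case.

For $e\in E_y$ we have $M_x^*e=-\hat r^*b^*e$, which gives the first formula of
(\ref{green}). So $u=K(\cdot,y)e$ satisfies
$\sum r_\mu\nabla_\mu u=-|r|^2\psi b^*e=-\frac14|r|^2Lu$. For any section $u$,
\begin{equation} \label{kelvin}
L(|r|^{-2}u)=|r|^{-2}Lu+4|r|^{-4}\sum r_\mu\nabla_\mu u \qquad (x\neq y).
\end{equation}
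The right-hand side vanishes in our case, and $u(y)=e$ accounts for the delta
function.
\pfend

\subsection{A priori estimates}

Define two non-negative functions on $\Omega\cap\real^4$ by
$$ m=\tr(\psi\phi^*)=|\phi f^{-1/2}|^2,\qquad p=\pi^{-2}\tr(\psi g\psi^*). $$

\begin{prop} \label{density}
For any datum of rank $n$:
$$ \Delta m=8\pi^2p-|F|^2,\qquad |F|^2\leq24m^2,\qquad m^2\leq\pi^2np . $$
\end{prop}

\pf
Let $e_0=1$ and $e_i=\s_i\s_4^*$ for $i=1,2,3$, and put $c_i=\psi e_i\phi^*$.
By (\ref{sections}), $|F|^2=8\sum_{i=1}^3|c_i|^2$. As $|c_i|\leq m$, this gives
the first inequality. For the second, write $b=b_0g^{1/2}$ with $b_0$ a partial
isometry. Then $m\leq|\psi g^{1/2}|\,|Pb_0|\leq(\pi^2p)^{1/2}n^{1/2}$.

To prove the identity, we compute the three terms in
$$ \Delta m=-\tr(L\psi\,\phi^*)-\tr\big(\psi(L\phi)^*\big)
   +2\sum_\mu\tr\big(\nabla_\mu\psi(\nabla_\mu\phi)^*\big). $$
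Differentiating $\sum\nabla_\mu\psi\,\s_\mu=0$ gives
$L\psi=\frac12\sum F_{\nu\mu}\psi\s_\mu\s_\nu^*$. Hence
$\tr(L\psi\,\phi^*)=\frac12|F|^2$. By (\ref{spinors}),
$\tr(\psi(L\phi)^*)=4\pi^2p$.

For the last term, put
$$ X=\sum_\nu\tau_\nu f^{-1}\tau_\nu,\qquad
   Y=\sum_{\nu\neq\lambda}\tau_\nu f^{-1}\tau_\lambda\otimes\s_\nu\s_\lambda^*. $$
By (\ref{derivs}) and (\ref{quat}),
$\sum_\mu\nabla_\mu\psi(\nabla_\mu\phi)^*=\psi(6X-2Y)\psi^*$. On the other hand,
$$ \phi^*\phi=b^*Pb=g-X-Y,\qquad \sum_{i=0}^3e_i\phi^*\phi e_i^*=4(g-X). $$
Subtract the first equation from the second, multiply by $\psi$ and $\psi^*$,
and take the trace:
$$ \tr\big(\psi(3g-3X+Y)\psi^*\big)=\sum_{i=1}^3|c_i|^2=\tfrac18|F|^2 . $$
So the last term equals $12\pi^2p-\frac12|F|^2$, and the identity follows.
\pfend

The next lemma says that an instanton controls every datum which induces it.

\begin{lem} \label{harnack}
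Let an instanton be given on a domain $U\subset\real^4$, and let $Q\subset U$
be compact. There is a constant $C$ such that every datum on $U$ inducing this
instanton satisfies $f_x\leq Cf_y$ for all $x,y\in Q$.
\end{lem}

\pf
By Proposition \ref{density}, $\Delta m\geq\frac8nm^2-|F|^2$. Take a closed ball
in $U$ of radius $R$ and centre $x_0$, and let $\eta=1-|x-x_0|^2/R^2$. At the
maximum of $\eta^2m$ on the ball we have $\eta^2\Delta m\leq C_0R^{-2}m$, with
$C_0$ absolute. Therefore
$$ \tfrac8n(\eta^2m)^2\leq\sup|F|^2+C_0R^{-2}\eta^2m $$
at that point, the supremum being over the ball. This is the argument of Keller
and Osserman. It shows that $m$ is locally bounded in terms of the instanton
alone.

Now $\Delta f^{-1}=-8f^{-1}(g-X)f^{-1}$, and $2(g-X)$ is the trace of
$\phi^*\phi$ over $S^-$. For $v\neq0$, the positive function
$h=\la f^{-1}v,v\ra$ thus satisfies
$$ 0\leq-\Delta h=4|\psi_v|^2\leq4mh . $$
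By Harnack's inequality \cite[Theorem 8.20]{GT}, $h(y)\leq Ch(x)$ on $Q$, with
$C$ independent of $v$ and of the datum. Hence $f_y^{-1}\leq Cf_x^{-1}$, which
is the assertion.
\pfend


\section{Construction of the data} \label{inv}

We now start from an instanton and produce a datum. We begin with a smooth
bounded domain $\Omega\subset\real^4$, and an instanton defined on a
neighbourhood of its closure.

Let $G:H^{-1}\to H^1_0$ be the inverse of $L$ with Dirichlet boundary
conditions, and let $G(x,y)$ be its kernel. On $H^1_0$ we have
$\|Du\|=\|\nabla u\|$. So $D$ has closed range, and $\Pi=1-DGD^*$ is the
orthogonal projection onto $\hh=\hh(\Omega)$. Define Toeplitz operators
$T_\mu=\Pi x_\mu\Pi$ on $\hh$, and set
\begin{equation} \label{toeplitz}
V=\hh,\qquad \kk=\hh\otimes S^-,\qquad b=1,\qquad a=\sum T_\mu\otimes\s_\mu .
\end{equation}

\begin{prop} \label{bounded}
The operators (\ref{toeplitz}) form a datum on $\Omega$ which induces the given
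instanton. Moreover $K(x,y)=4\pi^2|x-y|^2G(x,y)$, and $\psi_\chi=\pi\chi$ for
$\chi\in\hh$.
\end{prop}

\pf
{\em The ADHM equation.} If $\chi\in\hh$, then $D^*(x_\nu\chi)=-\chi\s_\nu$.
Hence
\begin{equation} \label{tnu}
T_\nu\chi=x_\nu\chi+D(G\chi\,\s_\nu).
\end{equation}
The last term is orthogonal to $\hh$, so for $\chi'\in\hh$:
\begin{equation} \label{tt}
\la T_\nu\chi,T_\mu\chi'\ra=\la x_\nu\chi,x_\mu\chi'\ra
-\la G\chi\,\s_\nu\s_\mu^*,\chi'\ra .
\end{equation}
Thus $[T_\mu,T_\nu]$ is ASD in $\mu,\nu$. This gives (\ref{adhm}), with
$f_y=\sum(T_\mu-y_\mu)^2$.

{\em Non-degeneracy.} Fix $y\in\Omega$ and put $r=x-y$. For $\chi\in\hh$, let
$\epsilon_\nu=(T_\nu-y_\nu)\chi$, so that
$\|\epsilon\|^2=\la f_y\chi,\chi\ra$. Choose a constant self-dual form
$J_{\mu\nu}$ which is an orthogonal matrix, and put
$$ w=\sum J_{\mu\nu}r_\mu\,G\chi\,\s_\nu\in H^1_0 . $$
Then $|w|=|r|\,|G\chi|$. We have $\sum J_{\mu\nu}\s_\nu\s_\mu^*=0$ and
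$\sum J_{\mu\nu}r_\mu r_\nu=0$, so (\ref{tnu}) gives
$Dw=\sum J_{\mu\nu}r_\mu\epsilon_\nu$. By Hardy's inequality,
$$ \|G\chi\|\leq\|\nabla w\|=\|Dw\|\leq C\|\epsilon\| . $$
Also $\|\,|r|\chi\|^2=\|\epsilon\|^2+4\la G\chi,\chi\ra$, by (\ref{tt}).

Suppose that a sequence of unit vectors $\chi_j$ had
$\la f_y\chi_j,\chi_j\ra\to0$. Then $\|\,|r|\chi_j\|\to0$. By elliptic
regularity a subsequence converges uniformly near $y$, necessarily to zero.
Hence $\|\chi_j\|\to0$, a contradiction. So $f_y$ is bounded below.

{\em The fibres.} Regard $\Xi\in\kk$ as an $E$-valued $2\times2$ matrix whose
rows lie in $\hh$, and associate to it the smooth section
$$ u_\Xi=4\pi G(\tr\Xi). $$
For a section $u$ of $E$, write $Du=\sum\nabla_\mu u\,\s_\mu^*$. From
(\ref{tnu}) and (\ref{quat}):
\begin{equation} \label{star}
M_y^*\Xi=\hat r^*\Xi+\tfrac1{2\pi}Du_\Xi .
\end{equation}
So if $M_y^*\Xi=0$ and $u=u_\Xi$, then
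\begin{equation} \label{xi}
\Xi=-\tfrac1{2\pi}|r|^{-2}\,\hat r\,Du .
\end{equation}
Taking the trace gives $Lu=-4|r|^{-2}\sum r_\mu\nabla_\mu u$. By
(\ref{kelvin}), $|r|^{-2}u$ is annihilated by $L$ away from $y$. It has zero
boundary values, so $u=4\pi^2|r|^2G(\cdot,y)u(y)$. In particular, the map
$\Xi\mapsto u_\Xi(y)$ is injective on $\ker M_y^*$.

Conversely, let $e\in E_y$, put $u=4\pi^2|r|^2G(\cdot,y)e$, and define $\Xi$ by
(\ref{xi}). Near $y$, extend $e$ by parallel transport along rays. Then
$\nabla e$ and $Le$ are $O(|r|)$, so $L(|r|^{-2}e)-4\pi^2\delta_ye$ lies in
$L^3$. Hence
\begin{equation} \label{param}
u=e+|r|^2w',\qquad w'\in W^{2,3}_{\rm loc}\subset C^0,
\end{equation}
and so $\Xi\in L^2$. Away from $y$, the identities (\ref{quat}) and
$\hat r\s_\mu^*\hat r=2r_\mu\hat r-|r|^2\s_\mu$ give
$$ D^*\big(|r|^{-2}\hat r\,Du\big)
   =|r|^{-2}\hat r\,\Big(Lu+4|r|^{-2}\sum r_\mu\nabla_\mu u\Big)=0 . $$
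A point is removable for an $L^2$ solution, so $\Xi\in\kk$. We also have
$4\pi\tr\Xi=Lu$ and $u\in H^1_0$, so $u_\Xi=u$. By (\ref{star}),
$M_y^*\Xi=0$. We denote this element $\Xi$ by $\iota_ye$.

{\em The metric.} Let $\tilde u=|r|^{-2}u=4\pi^2G(\cdot,y)e$, so that
$|r|^{-2}Du=D\tilde u+2|r|^{-2}\tilde u\,\hat r^*$. For $\Xi'\in\kk$ we have
$D^*(\hat r^*\Xi')=-2\tr\Xi'$, a scalar matrix. We integrate by parts; there is
no contribution from $y$, since $|\tilde u|\,|\hat r^*\Xi'|=O(|r|^{-1})$. This
gives
$$ \la\iota_ye,\Xi'\ra
 =-\frac1{2\pi}\int\big\la|r|^{-2}Du,\hat r^*\Xi'\big\ra
 =-\frac{-4+2}{2\pi}\int\la\tilde u,\tr\Xi'\ra
 =\la e,u_{\Xi'}(y)\ra . $$
Thus $\iota_y^*\Xi'=u_{\Xi'}(y)$, and
$\iota_x^*\iota_y=4\pi^2|x-y|^2G(x,y)$. By (\ref{param}), $\iota_y^*\iota_y=1$.
Since $\iota_y^*$ is injective on $\ker M_y^*$, the map
$\iota_y:E_y\to\ker M_y^*$ is unitary.

{\em The connection.} Under $\iota$, the section $P\Xi$ becomes $u_\Xi$. If
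$M_y^*\Xi=0$, this section has zero covariant derivative at $y$ for the induced
connection, by (\ref{sections}), and for the original one, by (\ref{star}).
Such sections span $E_y$, so the two connections agree. Finally,
$4\psi\Xi=Lu_\Xi=4\pi\tr\Xi$, which says that $\psi_\chi=\pi\chi$.
\pfend

\paragraph{Passing to the limit.}
Let $s_1,s_2$ be an orthonormal basis of $S^-$, and write
$\psi^\alpha(x):V\to E_x$ for the map $v\mapsto\psi_v(x)s_\alpha$, and similarly
$\phi^\alpha$. Let $B^{\alpha\beta}(x,y):E_y\to E_x$ be the components of the
reproducing kernel of $\hh(\Omega)$.

\begin{prop} \label{exist}
Every instanton on a domain $\Omega\subset\real^4$ is induced by a Dirichlet
datum on $\Omega$ which satisfies
\begin{equation} \label{bergman}
\psi^\alpha(x)\,g\,\psi^\beta(y)^*=\pi^2B^{\alpha\beta}(x,y).
\end{equation}
\end{prop}

\pf
Exhaust $\Omega$ by an increasing sequence of smooth, relatively compact
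domains $\Omega_j$ containing a point $o$. Take the data of Proposition
\ref{bounded}, and renorm each $V_j$ so that $f_o=1$. By Lemma \ref{harnack},
$f_x$ and $f_x^{-1}$ are bounded uniformly for $x$ in a compact set and $j$
large. So $a_j$ and $b_j$ are uniformly bounded too.

Fix a non-principal ultrafilter on $\mathbb N$, and take all limits along it.
Let $\kk$ be the space of bounded sequences $\xi_j\in\kk_j$, with inner product
$\lim\la\xi_j,\xi_j'\ra$, modulo null vectors. This is a Hilbert space, the
ultraproduct of the $\kk_j$. Define $V$ likewise. The operators $a=(a_j)$ and
$b=(b_j)$ satisfy (\ref{adhm}) and are non-degenerate on $\Omega$, and
$P_x=(P_{x,j})$. As $E_x$ is finite-dimensional, $\iota_x=(\iota_{x,j})$ is a
unitary map from $E_x$ onto the range of $P_x$.

Let $\xi=(\xi_j)\in\kk$. By (\ref{sections}) and (\ref{derivs}), all covariant
derivatives of the sections $\iota_j^*\xi_j$ are locally uniformly bounded. So
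their limit $\iota^*\xi$ is smooth, and its covariant derivative is the limit
of theirs, namely $\iota^*\psi\s_\mu M^*\xi$. Comparing with (\ref{sections}),
we see that $\iota$ identifies the given connection with the induced one.

The function $|G_j(\cdot,y)e|$ is subharmonic away from $y$. By (\ref{param})
and the maximum principle, it is at most $G^0(\cdot,y)|e|$, where $G^0$ is the
scalar Green's function of $\Omega$. Hence
$$ |K(x,y)e|\leq4\pi^2|x-y|^2G^0(x,y)|e| . $$
So the Dirichlet condition holds for $\xi$ in any $E_y$, and therefore on the
closed span of these spaces. On its orthogonal complement, $P_x$ vanishes.

Equation (\ref{bergman}) holds on each $\Omega_j$, so it remains to see that
$B_j\to B$ pointwise. The vector in $\hh(\Omega_j)$ representing a given point
evaluation has norm decreasing in $j$. Extend these vectors by zero. Any weak
limit lies in $\hh(\Omega)$ and represents the same evaluation there. Weak
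convergence of harmonic spinors implies pointwise convergence, and we are done.
\pfend

\subsection{Uniqueness}

The condition $\psi_v(x)=0$ says that $E_x$ is orthogonal to the image of
$f_x^{-1}v\otimes\cpx^4$ under $(a,b)$. It is therefore independent of the
position of $\infty$.

\begin{lem} \label{split}
Every Dirichlet datum is the direct sum of a datum of rank zero and a reduced
datum. It is reduced if and only if $v\mapsto\psi_v$ is injective. In that
case $M_z$ is injective for every $z\in S^4$.
\end{lem}

\pf
Place $\infty$ in $\Omega$, and renorm $V$ so that $g=1$. Then
$\kk=(V\otimes S^-)\oplus E_\infty$, and $b$ is the inclusion. Let $V_0$ be the
closed subspace of those $v$ with $\psi_v\equiv0$.

For $v\in V_0$ we have $L\phi_v=0$. The section $\phi_v$ is bounded. It tends
to zero at regular boundary points, and at $\infty$ because $P_\infty b=0$. By
(MP), $\phi_v=0$. The last formula of (\ref{spinors}) now gives
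$t_\nu v\in V_0$. Moreover $P_xa=\phi\,\hat x$ vanishes on $V_0\otimes S^+$,
and by continuity so does $P_\infty a$. Since the $t_\nu$ are self-adjoint,
$(V_0,V_0\otimes S^-)$ is a direct summand. It has rank zero, as $\phi$
vanishes on it.

On the complementary summand $v\mapsto\psi_v$ is injective. Conversely, $\psi$
vanishes on any summand of rank zero. This proves the first two statements.

For the last, place $\infty$ at $z$ and suppose that $gv=0$. Then $b$ vanishes
on $v\otimes S^-$, and so does $a^*b$. Hence $t_\nu v=0$ and $f_xv=f_0v$ for all
$x$. So $\psi_{f_0v}=\phi_v=0$, which gives $f_0v=0$. As $f_x$ is invertible on
$\Omega$, we conclude that $v=0$.
\pfend

\begin{thm} \label{main}
Let $\Omega$ be any domain in $S^4$. Every instanton on $\Omega$ is induced by a
reduced Dirichlet datum on $\Omega$. Every isomorphism between the instantons
induced by two such data comes from a unique isomorphism of the data.

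In particular, if the complement of $\Omega$ is polar, the ADHM construction is
a bijection between isomorphism classes of reduced data on $\Omega$ and gauge
equivalence classes of instantons on $\Omega$.
\end{thm}

\pf
For existence, place $\infty$ outside $\Omega$ and apply Proposition
\ref{exist} and Lemma \ref{split}.

Now take two reduced Dirichlet data, and identify their instantons by the given
isomorphism. Place $\infty$ in $\Omega$ and arrange that $g=g'=1$. For
$e\in E_y$, consider
$$ |x-y|^{-2}\big(K(x,y)-K'(x,y)\big)e . $$
By (\ref{green}) it is annihilated by $L$, also at $y$, and so is smooth. It is
bounded, and tends to zero at $\infty$ and at the regular boundary points. By
(MP), $K=K'$.

For $r\neq0$, the matrices $\s_\mu\hat r^*$ span all $2\times2$ matrices. So the
first formula of (\ref{green}) shows that
$\psi^\alpha(x)\phi^\beta(y)^*$ is the same for the two data. Applying $L$ in
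the variable $y$, we find that $\psi^\alpha(x)\psi^\beta(y)^*$ is also the same.
By Lemma \ref{split}, the ranges of the $\psi^\beta(y)^*$ span a dense subspace
of $V$, and likewise for $V'$. Hence there is a unique unitary map $V\to V'$
which intertwines $\psi$ and $\psi'$. We use it to identify $V$ with $V'$.

It follows that $\phi=\phi'$. By (\ref{spinors}) and the injectivity of $\psi$,
we get $t_\nu=t'_\nu$. Then $\psi f=\phi$ gives $f_0=f_0'$.

The ranges of $a$ and $b$, together with the spaces $E_x$, span $\kk$. All inner
products between their elements are given by
$$ a^*a=f_0,\quad b^*b=1,\quad b^*a=\sum t_\mu\s_\mu,\quad P_xb=\phi,\quad
   P_xa=\phi\,\hat x,\quad P_xP_y=K . $$
These agree for the two data. So there is a unique unitary map $\kk\to\kk'$
which intertwines $a$ and $b$ and induces the given map of bundles. Any
isomorphism of the data inducing that map is unitary on $V$ and intertwines
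$\psi$, so it is the one we have found.
\pfend

\noindent{\bf Remark 1:} By uniqueness, the reduced Dirichlet datum of an
instanton on $\Omega\subset\real^4$ always satisfies (\ref{bergman}), since
removing a summand of rank zero does not change the left-hand side.

\noindent{\bf Remark 2:} The proof shows that the Dirichlet Green's function of
any instanton, multiplied by $|x-y|^2$, is a positive definite kernel.


\section{Harmonic spinors and the Nahm transform} \label{transform}

From now on $\Omega\subset\real^4$, unless we say otherwise. We first put the
data into a more familiar form, at the price of using unbounded operators.

An {\em ADHM system} consists of Hilbert spaces $\hh$ and $W$, a dense subspace
$V\subset\hh$, symmetric operators $T_\mu:V\to\hh$, and a map
$\Theta:V\otimes S^+\to W$. We require that $V$ be complete in the joint graph
norm, and that
\begin{equation} \label{flat}
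\sum_{\mu<\nu}[T_\mu,T_\nu]\otimes\s_\mu^*\s_\nu+(\Theta^*\Theta)_0=0
\end{equation}
as sesquilinear forms on $V\otimes S^+$. Here the subscript denotes the part
which is trace-free on $S^+$. Thus (\ref{flat}) is the ASD equation for the four
operators $T_\mu$, with source $\Theta$. A system defines a datum by
\begin{equation} \label{system}
\kk=(\hh\otimes S^-)\oplus W,\qquad
M_x=\Big(\sum(T_\mu-x_\mu)\otimes\s_\mu,\ \Theta\Big).
\end{equation}

\begin{prop} \label{flatform}
The reduced Dirichlet datum of an instanton on $\Omega$ comes from a system,
unique up to unitary equivalence. The space $\hh$ is canonically $\hh(\Omega)$,
and $p=\sum|\chi_i|^2$ for any orthonormal basis $\chi_i$ of $\hh(\Omega)$. If
$\Omega=\real^4$, then
\begin{equation} \label{position}
\la T_\mu v,\chi\ra=\int x_\mu\la v,\chi\ra
\end{equation}
for all $v\in V$ and all $\chi\in\hh$ with $|x|\chi\in L^2$.
\end{prop}

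\pf
By Lemma \ref{split}, $g$ is injective. Let $\hh$ be the completion of $V$ for
the norm $\la gv,v\ra^{1/2}$. Then $b$ identifies $\hh\otimes S^-$ with a closed
subspace of $\kk$, and we let $W$ be its orthogonal complement. Since
$b^*a=\sum t_\mu\s_\mu$, the two components of $a$ have the form (\ref{system}),
with $T_\mu$ symmetric. Equation (\ref{adhm}) becomes (\ref{flat}). The graph
norm is equivalent to the norm defined by $f_x$ for any $x\in\Omega$, so $V$ is
complete. These choices are forced by (\ref{system}).

The map $v\mapsto\pi^{-1}\psi_{gv}$ extends to $\hh$, and is injective there by
Lemma \ref{split}. Its image, with the norm of $\hh$, is a Hilbert space of
spinors whose reproducing kernel is $B$, by (\ref{bergman}). So it is
$\hh(\Omega)$. The formula for $p$ is the trace of (\ref{bergman}) on the
diagonal.

Under this identification, (\ref{spinors}) reads
$T_\mu v-x_\mu v=\frac1{4\pi}D(\phi_v\s_\mu)$, and $\phi_v$ is bounded. Pair this
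with $\chi$, using a cut-off function at radius $R$, and integrate by parts. The
error is at most
$$ \frac CR\int_{R<|x|<2R}|\chi|\leq C'\,\|\,|x|\chi\|_{L^2(|x|>R)}, $$
which tends to zero.
\pfend

\begin{thm} \label{index}
Let an instanton of rank $n$ be given on $\Omega$. Let $p$ be the density of its
$L^2$ harmonic spinors, and let $q=|F|^2/8\pi^2$.
\begin{enumerate}
\item We have $q\leq3np$ at every point.
\item For every real function $\eta\in C_c^\infty(\Omega)$,
$$ \bigg|\Big(\int\eta^4p\Big)^{1/2}-\Big(\int\eta^4q\Big)^{1/2}\bigg|
   \leq\frac{\sqrt n}{2\pi}\,\big\|\,|\eta\Delta\eta|+3|d\eta|^2\big\|_{L^2}. $$
\item If $\Omega=\real^4$ and the instanton is invariant under a discrete group
$\Gamma$ of Euclidean motions, then
$$ \int_{\real^4/\Gamma}p=\frac1{8\pi^2}\int_{\real^4/\Gamma}|F|^2\ \in[0,\infty]. $$
\end{enumerate}
\end{thm}

\pf
Apply Proposition \ref{density} to the reduced Dirichlet datum. The first
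statement is immediate. Put $h=|\eta\Delta\eta|+3|d\eta|^2$, so that
$|\Delta\eta^4|\leq4\eta^2h$. Then
\begin{equation} \label{cutoff}
8\pi^2\Big|\int\eta^4(p-q)\Big|=\Big|\int m\,\Delta\eta^4\Big|
\leq4\int\eta^2mh\leq4\pi\sqrt n\,\Big(\int\eta^4p\Big)^{1/2}\|h\|_{L^2}.
\end{equation}
This implies the second statement.

For the third, note that $m,p,q$ are $\Gamma$-invariant, by Theorem \ref{main}.
So (\ref{cutoff}) holds on $\real^4/\Gamma$. Let $N_R$ be the $R$-neighbourhood
of an orbit. Let $\eta_R$ be the convolution of the indicator function of
$N_{2R}$ with a radial mollifier of radius $R$. It is invariant, equals 1 on
$N_R$, and is supported in the closure of $N_{3R}$. We have $h=O(R^{-2})$, and
$N_{3R}/\Gamma$ has volume $O(R^4)$. So $\|h\|_{L^2}$ is bounded independently
of $R$.

By the second statement, the two integrals are both finite or both infinite. If
they are finite, then $m\in L^2(\real^4/\Gamma)$. Since $h$ vanishes on $N_R$,
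it follows that $\int\eta_R^2mh\to0$, and (\ref{cutoff}) shows that the
integrals are equal.
\pfend

The left-hand side of the last formula is the $\Gamma$-dimension of $\hh$ in the
sense of Atiyah \cite{A1}. Note that no asymptotic analysis has been used.

\begin{cor} \label{finite}
If $\hh(\Omega)$ is finite-dimensional, the instanton extends to $S^4$ and is
given by ADHM matrices of size $\dim\hh(\Omega)$.
\end{cor}

\pf
The spaces $V$ and $\kk$ are finite-dimensional. By Lemma \ref{split}, the datum
is then non-degenerate at every point of $S^4$.
\pfend

Taking $\Gamma$ trivial in Theorem \ref{index}, we recover both the theorem of
\cite{ADHM} and Uhlenbeck's theorem \cite{U} that an instanton of finite energy
on $\real^4$ extends over $\infty$.

\subsection{Instantons with symmetry}

An instanton is {\em $\Gamma$-equivariant} if the action of $\Gamma$ on $\Omega$
is lifted to a unitary action on $E$ which preserves the connection. We regard
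groups of conformal maps as subgroups of the double cover $SL(2,\quat)$.

\begin{thm} \label{nahm}
Let $\Gamma\subset SL(2,\quat)$ be any subgroup preserving a domain
$\Omega\subset S^4$.
\begin{enumerate}
\item The ADHM construction is a bijection, on isomorphism classes, between
$\Gamma$-equivariant instantons on $\Omega$ and reduced Dirichlet data on
$\Omega$ with representations of $\Gamma$ on $V$ and $\kk$, the latter unitary,
for which $(a,b):V\otimes\cpx^4\to\kk$ is equivariant.
\item Suppose that $\Omega\subset\real^4$ and that $\Gamma$ consists of
Euclidean motions. Then these data are the reduced Dirichlet systems on $\Omega$
with unitary representations of $\Gamma$ on $\hh$ and $W$, such that $V$ is
preserved, $\Theta$ is equivariant, and the $T_\mu$ transform like the
coordinates. For a translation $\lambda$, this means
$U_\lambda^*T_\mu U_\lambda=T_\mu+\lambda_\mu$.
\item Suppose moreover that $\Omega=\real^4$, that $\Gamma$ contains two linearly
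independent translations, and that $E$ has no non-zero parallel sections. Then
$W=0$, so that $[T_\mu,T_\nu]$ is anti-self-dual.
\end{enumerate}
\end{thm}

\pf
Each $\gamma\in\Gamma$ gives an isomorphism between the instanton and its
pull-back. By Theorem \ref{main}, this comes from a unique isomorphism between
the datum and its transform under $\gamma$. Uniqueness gives the group law.
Conversely, an action on the datum induces one on the instanton. This proves the
first statement.

A Euclidean motion changes $b$ only by a unitary matrix on $S^-$. So its action
on $V$ preserves the form $g$, and its action on $\kk$ preserves the splitting
(\ref{system}). The second statement now follows from Proposition
\ref{flatform}.

For the third, let $w_i$ be an orthonormal basis of $W$. Since $b^*w_i=0$, we
have $L(Pw_i)=0$ by (\ref{sections}). The smooth function
$\sum|Pw_i|^2$ is invariant and bounded by $n$, and its Laplacian is
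$2\sum|\nabla(Pw_i)|^2$. A bounded subharmonic function on $T^2\times\real^2$ is
constant. So each $Pw_i$ is parallel, and hence zero.

By (\ref{sections}), $\psi\s_\mu a^*w_i=0$ for all $\mu$. The injectivity of
$\psi$ gives $a^*w_i=0$. Thus $w_i\in E_x$, and $w_i=Pw_i=0$.
\pfend

Let us see what the theorem says in the situations of the introduction.

\paragraph{Periodic instantons.}
Let $\Lambda$ be a closed group of translations. Fourier analysis along
$\Lambda$ writes $\hh(\real^4)$ as a direct integral of spaces $\hh_\xi$ over the
dual group $\hat\Lambda$. Here $\hh_\xi$ is the $L^2$-kernel of the Dirac
operator on $\real^4/\Lambda$ twisted by the character $\xi$. These are the
fibres of Nahm's bundle. By (\ref{position}), the $T_\mu$ are the compressions of
the coordinates, which is the usual definition of the transformed connection and
Higgs fields. So Theorem \ref{nahm} inverts the Nahm transform for every
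$\Lambda$-invariant instanton, provided one retains the domain $V$ and the
source $\Theta$.

For discrete $\Lambda$, with Haar measure of total mass one, Theorem \ref{index}
becomes
$$ \int_{\hat\Lambda}\dim\hh_\xi\,d\xi=\frac1{8\pi^2}\int_{\real^4/\Lambda}|F|^2 . $$
For $\Lambda=\zed^2$, the last part of Theorem \ref{nahm} shows that the
transformed object has no source term, whatever the energy. This answers the
question of \cite{J} for all doubly-periodic instantons, with operators
satisfying Hitchin's equations in the sense of (\ref{flat}) taking the place of
singular Higgs pairs.

\paragraph{Rotations.}
Solutions of the Bogomolny equation on hyperbolic 3-space are the
circle-equivariant instantons on $\real^4\setminus\real^2$ \cite{A2}. The
complement of this domain is polar. Thus every solution, of any mass, comes from
a unique reduced system graded by the weights of the circle. The operator
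$T_1+iT_2$ preserves the grading and $T_3+iT_4$ shifts it by one, so (\ref{flat})
is the discrete Nahm equation of \cite{BA}, with Hilbert spaces at the vertices.

For a screw motion, the space $\hh$ decomposes over a circle. The complex
coordinate on the plane of rotation shifts the spectral parameter by the angle,
so (\ref{flat}) is a delay equation of the kind studied in \cite{CoH}. Theorems
\ref{index} and \ref{nahm} apply equally to rational and irrational angles.

\paragraph{Kleinian manifolds.}
If $\Gamma$ acts freely and properly discontinuously on $\Omega$, modulo
$\pm1$, the first part of Theorem \ref{nahm} describes all instantons on
$\Omega/\Gamma$. Taking $\Omega$ to be a ball, this includes all oriented
complete hyperbolic 4-manifolds.


\section{Conclusion}

We have shown that every instanton on a domain of $S^4$ is given by a canonical
solution of the ADHM equation. On a flat domain, the solution acts on the $L^2$
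harmonic spinors, and on $\real^4$ the size of that space is exactly the energy.
The Nahm transforms for particular symmetry groups are the equivariant parts of
this single correspondence.

The results do not replace the finer work done in each classical case. The
behaviour of the instanton at infinity is encoded in the domain $V$ and the
source $\Theta$, and we have not translated it into poles and residues, as is
done for doubly-periodic instantons in \cite{J,BJ,M}. Likewise, for an explicit
solution of (\ref{flat}), non-degeneracy and finiteness of the rank still have
to be checked.

Several questions are left open:
\begin{itemize}
\item For a hyperbolic monopole of finite energy and non-integral mass, which
weight spaces of $\hh$ are finite-dimensional? Can the others be replaced by a
boundary condition on the discrete Nahm equation?
\item Which property of the operators $T_\mu$ corresponds to bounded curvature
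on $\real^4$, or to a given rate of growth of the energy?
\item Does Theorem \ref{main} have an analogue on domains in ALE and ALF spaces?
\end{itemize}


\end{document}
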